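\documentclass{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\im}{\operatorname{im}}
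\newcommand{\MC}{\operatorname{MC}}
\newcommand{\Del}{\operatorname{Del}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tors}{\operatorname{Tors}}
\newcommand{\Art}{\mathbf{Art}}
\newcommand{\act}{/\!\!/}

\begin{document}

\title{The Goldman--Millson theorem for singular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14F35, 14D15, 32J27, 17B70}
\keywords{Differential graded Lie algebras, representation schemes, normal varieties}


\begin{abstract}
We prove that the representation schemes of the fundamental group of a normal complex projective variety have quadratic singularities at every reductive representation, and that the unipotent radicals of its relative completions are quadratically presented. Both facts are special cases of an explicit description of the deformations of local systems on varieties with arbitrary singularities.
\end{abstract}

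\maketitle

\section*{Introduction}

The theorem of Goldman and Millson was among the first applications of differential graded Lie algebras to a moduli problem. Let $\Gamma$ be the fundamental group of a compact K\"ahler manifold, and let $\rho\colon\Gamma\to G$ be a representation into a linear algebraic group with Lie algebra $\fg$. Assume that $\rho$ is \emph{reductive}, i.e., that the Zariski closure of its image is a reductive group. Then the germ at $\rho$ of the scheme $\Hom(\Gamma,G)$ is isomorphic to the germ at $0$ of the quadratic cone
\begin{equation}\label{equ.cone}\tag{$*$}
\{u\in Z^1(\Gamma,\fg)\mid [u,u]=0\ \text{ in } H^2(\Gamma,\fg)\}.
\end{equation}
This was proved in \cite{GM88} for unitary representations and for variations of Hodge structure, and by Simpson \cite{Sim92} in general. Its group theoretic counterpart is the quadratic presentation of the Malcev completion of $\Gamma$ \cite{DGMS75} and of the unipotent radicals of its relative completions \cite{Hai98,Pri07}.

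For singular varieties the theorem is false. Every finitely presented group is the fundamental group of an irreducible projective variety \cite{Sim11}, and also of a projective surface with simple normal crossings \cite{KK14}, and the representation schemes of such groups can be arbitrarily singular \cite{KM98}. The varieties in these examples are not normal. For \emph{normal} projective varieties, Arapura, Dimca and Hain \cite{ADH16} proved that the fundamental group is $1$-formal, and described the jump loci of rank one local systems. Their result gives the Goldman--Millson theorem at the trivial representation and, through finite \'etale covers, at representations with finite image. As far as we know, the case of a general reductive representation has remained open. We settle it in this paper.

\begin{maintheorem}
Let $X$ be a connected normal complex projective variety or, more generally, a connected unibranch compact complex space in Fujiki's class $\sC$, and let $\Gamma=\pi_1(X)$.
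\begin{enumerate}
\item For every complex linear algebraic group $G$ and every reductive $\rho\colon \Gamma\to G$, the germ of the scheme $\Hom(\Gamma,G)$ at $\rho$ is analytically isomorphic to the germ at $0$ of the cone \eqref{equ.cone}.
\item The unipotent radical of the completion of $\Gamma$ relative to any Zariski dense representation into a complex reductive group is quadratically presented.
\end{enumerate}
\end{maintheorem}

The geometric picture is the following. If $f\colon Y\to X$ is a K\"ahler resolution, then $\Hom(\pi_1(X),G)$ is the closed subscheme of $\Hom(\pi_1(Y),G)$ consisting of the representations which are trivial on the fibers of $f$. A subscheme of a quadratic cone may have any singularity, and the fibers of $f$ are themselves singular, so this alone says little. However, in degree $1$ the formality of $Y$ holds in a strict form. Every class $h\in H^1(Y,\fg)$ with $[h,h]=0$ determines a canonical formal solution
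\[ \alpha(h)=\alpha_1(h)+\alpha_2(h,h)+\cdots \]
of the Maurer--Cartan equation, and the \emph{differential form} $\alpha(h)$, and not only its gauge class, commutes with holomorphic pullbacks. Hence, if $h$ vanishes on a resolution of each component of a fiber, then $\alpha(h)$ vanishes identically there. In this case the holonomy of every loop in the fiber is left unchanged, including the loops which run through several components. Therefore $\Hom(\pi_1(X),G)$ is a \emph{linear} section of the cone of $Y$.

The same argument describes what happens for arbitrary singularities (Theorem~\ref{thm.general}). For instance, if $X$ is irreducible and $\rho$ is reductive on $\pi_1(Y)$, then the formal neighborhood of $\rho$ is a family of cones over the space of deformations which are trivial on $Y$, cut out by equations of degree $1$ and $2$ (Corollary~\ref{cor.arbitrary}). We also obtain the above theorem for every quotient of a K\"ahler group by the fundamental groups of a family of subvarieties, contractible or not (Proposition~\ref{prop.quotients}). Example~\ref{ex.symplectic} gives groups which are excluded by our theorem although all their finite index subgroups are $1$-formal.

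Several ideas in the proof come from earlier work. The normalization of Maurer--Cartan elements by a second differential underlies \cite{DGMS75,GM88,Sim92} and is used explicitly in \cite{ES11}. The study of local systems on a singular variety by descent from smooth ones is developed in \cite{Sim11}. The principle that triviality on the components of a subvariety forces triviality on the whole subvariety is central in the work on the Shafarevich conjecture \cite{Kat97,EKPR12,BBT24}, where it is derived from the strictness of weight filtrations. The weights on deformation rings and on fundamental groups constructed in \cite{ES11,BBT24,Pri09} suggest another route to the above theorem. Here we use no mixed structure, and we get the equations explicitly.

The algebraic part of the argument is carried out in an abstract setting. The de Rham complex is replaced by a graded Lie algebra with two differentials. The coefficients $\fg\otimes\fm_A$ of deformation theory are replaced by an arbitrary local system of nilpotent Lie algebras, which lets us treat the two parts of the theorem at once.

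\tableofcontents

\bigskip
\section{Notational setup}

Vector spaces, Lie algebras and algebraic groups are defined over $\C$, and local systems have finite rank. We write $\Art$ for the category of local Artin $\C$-algebras with residue field $\C$, and $\fm_A$ for the maximal ideal of $A\in\Art$. If a group $H$ acts on a set $S$, then $S\act H$ is the action groupoid: its objects are the elements of $S$, and the morphisms $s\to s'$ are the elements $u\in H$ with $us=s'$.

For a nilpotent DG-Lie algebra $L$ in nonnegative degrees we set
\[ \MC(L)=\{x\in L^1\mid dx+\tfrac12[x,x]=0\},\qquad \Del(L)=\MC(L)\act\exp(L^0), \]
where the action is the gauge action
\[ e^a\ast x=x+\sum_{k\ge 0}\frac{(\ad a)^k}{(k+1)!}\,([a,x]-da). \]
We also set $Q(L)=\{h\in H^1(L)\mid [h,h]=0\}$.

Complex spaces are reduced and Hausdorff. A compact K\"ahler manifold may have finitely many connected components, of different dimensions. A compact complex space $X$ is \emph{of class $\sC$} if there is a bimeromorphic holomorphic map $Y\to X$ with $Y$ a compact K\"ahler manifold; we call such a map a K\"ahler resolution. By Chow's lemma and resolution of singularities, every complete algebraic variety is of class $\sC$. The space $X$ is \emph{unibranch} if its normalization map is a homeomorphism.

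\begin{definition}
A \emph{coefficient system} on a complex space $T$ is a local system $\fn$ of nilpotent Lie algebras. It is \emph{semisimple} if its monodromy representation on every connected component of $T$ is completely reducible. We denote by $N=\exp(\fn)$ the associated locally constant sheaf of groups, and by $\Tors(T,N)$ the groupoid of right $N$-torsors on $T$.
\end{definition}

Thus the word semisimple always refers to the monodromy and never to the bracket. Pullbacks of $\fn$ and $N$ will be denoted by the same letters.

Assume that $T$ is connected, with base point $x$ and fundamental group $\Gamma$. A coefficient system is then the same as a nilpotent $\Gamma$-Lie algebra, i.e., a finite dimensional nilpotent Lie algebra with an action of $\Gamma$, and we also write $\fn,N$ for the stalks at $x$. A torsor $P$ and a point $v\in P_x$ give a map $z\colon\Gamma\to N$ by the rule $\gamma(v)=v\,z(\gamma)$. In this way the isomorphism classes of pointed torsors correspond to the elements of
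\[ Z^1(\Gamma,N)=\{z\colon\Gamma\to N\mid z(\gamma\gamma')=z(\gamma)\,\gamma(z(\gamma'))\}. \]
The group $N$ acts on cocycles by $(n\cdot z)(\gamma)=n\,z(\gamma)\,\gamma(n)^{-1}$, and replacing $v$ by $vn^{-1}$ replaces $z$ by $n\cdot z$. The natural map $H^i(\Gamma,\fn)\to H^i(T,\fn)$ preserves brackets, is bijective for $i\le 1$ and is injective for $i=2$. Hence the set
\[ Q(\Gamma,\fn)=\{h\in H^1(\Gamma,\fn)\mid [h,h]=0\in H^2(\Gamma,\fn)\} \]
coincides with the set $Q(T,\fn)$ defined in the same way by the cohomology of $T$.

\begin{lemma}\label{lem.secondorder}
Let $\fn$ be a nilpotent $\Gamma$-Lie algebra and put $\fn'=\fn\otimes t\,\C[t]/(t^3)$. If $\gamma\mapsto\exp(a(\gamma)t+b(\gamma)t^2)$ belongs to $Z^1(\Gamma,\exp\fn')$, then $a$ is a cocycle whose class belongs to $Q(\Gamma,\fn)$.
\end{lemma}

\begin{proof}
By the Baker--Campbell--Hausdorff formula the cocycle condition reads
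\[ a(\gamma\gamma')=a(\gamma)+\gamma a(\gamma'),\qquad b(\gamma\gamma')=b(\gamma)+\gamma b(\gamma')+\tfrac12[a(\gamma),\gamma a(\gamma')]. \]
The second equality says that the $2$-cocycle $[a,a]$ is a coboundary.
\end{proof}

\bigskip
\section{Canonical solutions of the Maurer--Cartan equation}

\begin{definition}
A \emph{$d\delta$-algebra} is a graded Lie algebra $L$, concentrated in nonnegative degrees, with two derivations $d,\delta$ of degree $+1$ such that $d^2=\delta^2=d\delta+\delta d=0$ and
\begin{equation}\label{equ.ddelta}
\ker d\cap\im\delta=\im d\delta=\ker\delta\cap\im d .
\end{equation}
A morphism of $d\delta$-algebras is a morphism of graded Lie algebras commuting with $d$ and $\delta$. We say that $L$ is \emph{split nilpotent} if $L=V_1\oplus\cdots\oplus V_r$, where the $V_i$ are graded subspaces stable under $d$ and $\delta$, and $[L,V_i]\subseteq V_{i+1}\oplus\cdots\oplus V_r$ for every $i$.
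\end{definition}

Cohomology and Maurer--Cartan elements are always taken with respect to $d$. We write $K=\ker\delta$ and $I=\im\delta$. Then $K$ is a DG-Lie subalgebra of $L$ and $I$ is a differential ideal of $K$, with $I^0=0$. The next lemma is the usual formality argument of \cite{DGMS75}.

\begin{lemma}\label{lem.formality}
Let $L$ be a $d\delta$-algebra. Then $I$ is acyclic, the differential of $K/I$ is zero, and the inclusion $K\to L$ is a quasi-isomorphism. Hence there is a natural exact sequence of DG-Lie algebras
\[ 0\to I\to K\xrightarrow{\;\pi\;}H^*(L)\to 0, \]
where $\pi$ sends every $d$-closed element to its class. Moreover $K^0=H^0(L)$.
\end{lemma}

\begin{proof}
If $x\in I$ and $dx=0$, then $x=d\delta y\in dI$. If $x\in K$, then $dx\in\ker\delta\cap\im d\subseteq I$. If $x\in K$ is exact in $L$, then $x=d\delta y$ is exact in $K$. If $x\in L$ and $dx=0$, then $\delta x\in\ker d\cap\im\delta$, so $\delta x=\delta dy$ for some $y$, and $x-dy\in K$. Finally, $\im d\delta$ is zero in degree $1$, so \eqref{equ.ddelta} shows that an element of $L^0$ is $d$-closed if and only if it is $\delta$-closed.
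\end{proof}

\begin{proposition}\label{prop.canonical}
Let $L$ be a split nilpotent $d\delta$-algebra.
\begin{enumerate}
\item For every $h\in Q(L)$ there is a unique $\alpha(h)\in\MC(K)$ with $\pi\alpha(h)=h$, and every element of $\MC(K)$ is of this form.
\item Every element of $\MC(L)$ is gauge equivalent to $\alpha(h)$ for some $h\in Q(L)$.
\item For $a\in L^0$ we have $e^a\ast\alpha(h)=\alpha(h')$ if and only if $a\in H^0(L)$ and $h'=e^{\ad a}h$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $r$, the case $L=0$ being trivial. The subspace $V=V_r$ is a central ideal, and $L\cong V\oplus\bar L$ compatibly with $d$ and $\delta$, where $\bar L=L/V$. Hence $V$ and $\bar L$ satisfy \eqref{equ.ddelta}, and we have compatible decompositions of complexes $K=K_V\oplus\bar K$, $I=I_V\oplus\bar I$ and $H^*(L)=H^*(V)\oplus H^*(\bar L)$. We denote images in $\bar L$ by a bar.

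(1) Clearly $\pi$ maps $\MC(K)$ into $Q(L)$. Given $h\in Q(L)$, choose $x\in K^1$ with $\bar x=\alpha(\bar h)$ and $\pi x=h$; this is possible because $K_V\to H^*(V)$ is surjective. The element $R=dx+\frac12[x,x]$ lies in $K_V^2$, and $\pi R=\frac12[h,h]=0$, so that $R\in I_V^2$. By the Jacobi identity $dR=[R,x]$, which vanishes since $V$ is central. As $I_V$ is acyclic, we have $R=-dy$ with $y\in I_V^1$, and $x+y$ is the required solution. By induction, two solutions differ by a $d$-closed element of $I_V^1$, and such an element lies in $dI_V^0=0$.

(2) Let $x\in\MC(L)$. By induction, after a gauge transformation we may assume that $\bar x\in\bar K$. Then $\delta x\in V\cap\im\delta=\delta V$ and
\[ d\delta x=-\delta dx=\tfrac12\delta[x,x]=[\delta x,x]=0 . \]
Therefore $\delta x=\delta dv$ for some $v\in V^0$, and $e^v\ast x=x-dv$ belongs to $\MC(K)$.

(3) If $a\in H^0(L)=K^0$, then $e^a\ast\alpha(h)=e^{\ad a}\alpha(h)$ belongs to $\MC(K)$ and is mapped by $\pi$ to $e^{\ad a}h$. It remains to prove that $e^a\ast\alpha(h)\in K$ implies $a\in K^0$. By induction $\bar a\in\bar K^0$, so $a=b+v$ with $b\in K^0$ and $v\in V^0$. Then $e^a\ast\alpha(h)=e^b\ast\alpha(h)-dv$, whence $dv\in\ker\delta\cap\im d$. This space is zero in degree $1$, and so $v\in H^0(L)$.
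\end{proof}

\begin{remark}\label{rem.natural}
By uniqueness we have $\alpha(0)=0$, and $\varphi(\alpha(h))=\alpha(\varphi(h))$ for every morphism $\varphi$ between split nilpotent $d\delta$-algebras. Here $\varphi$ is not required to preserve the splittings. If the bracket of $L$ is zero, then $\alpha(h)$ is a cocycle representing $h$.
\end{remark}

\bigskip
\section{Torsors on compact K\"ahler manifolds}

For a local system $V$ on a manifold $M$, let $(A^*(M,V),d)$ be the de Rham complex of smooth forms with values in $V$. The only analytic input of the paper is the following theorem of Corlette and Simpson.

\begin{theorem}[{\cite{Cor88}, \cite[Sections 1 and 2]{Sim92}}]\label{thm.simpson}
For every compact K\"ahler manifold $M$ and every semisimple local system $V$ on $M$ there is an operator $\delta$ of degree $+1$ on $A^*(M,V)$ with the following properties:
\begin{enumerate}
\item $\delta^2=d\delta+\delta d=0$, and \eqref{equ.ddelta} holds;
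\item $\delta$ commutes with morphisms of semisimple local systems, and satisfies the Leibniz rule for the products $A^*(M,V)\otimes A^*(M,W)\to A^*(M,V\otimes W)$;
\item if $\varphi\colon M'\to M$ is a holomorphic map of compact K\"ahler manifolds, then $\varphi^*V$ is semisimple and $\varphi^*\delta=\delta\varphi^*$.
\end{enumerate}
\end{theorem}

\begin{remark}
In the terminology of \cite{Sim92}, a local system is semisimple if and only if it underlies a harmonic bundle. In this case $d=D'+D''$, and we take $\delta=D'$. Item (1) is the principle of two types \cite[Lemma 2.1]{Sim92}. Harmonic bundles are stable under duals, tensor products and holomorphic pullbacks, and their flat sections are killed by $D'$ and $D''$ \cite[Lemma 1.2]{Sim92}. Applied to $\Hom(V,W)$, the last fact shows that $\delta$ commutes with morphisms and does not depend on the harmonic metric. This gives (2) and (3).
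\end{remark}

\begin{corollary}\label{cor.derham}
If $\fn$ is a semisimple coefficient system on a compact K\"ahler manifold $M$, then $A^*(M,\fn)$ is a split nilpotent $d\delta$-algebra, functorially in $M$ and in $\fn$.
\end{corollary}

\begin{proof}
The bracket $\fn\otimes\fn\to\fn$ is a morphism of local systems, so $\delta$ is a derivation. By semisimplicity, the lower central series of $\fn$ splits as a filtration of local systems.
\end{proof}

We now recall the relation between Maurer--Cartan elements and torsors, cf. \cite{GM88}. Let $\fn$ be any coefficient system on a manifold $M$. For $\alpha\in\MC(A^*(M,\fn))$, let $P_\alpha$ be the sheaf of smooth local sections $g$ of the flat bundle of groups $N$ such that $g\ast0=\alpha$. The stabilizer of $0$ consists of the flat sections, and $P_\alpha$ has local sections by the Frobenius theorem. Hence $P_\alpha$ is a right $N$-torsor. Evaluation at a point $y\in M$ gives a bijection
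\begin{equation}\label{equ.stalks}
(P_\alpha)_y=N_y ,
\end{equation}
which we use as an identification from now on. For a smooth map $\varphi$ we have $\varphi^*P_\alpha=P_{\varphi^*\alpha}$, compatibly with \eqref{equ.stalks}.

\begin{lemma}\label{lem.dictionary}
The functor $\Del(A^*(M,\fn))\to\Tors(M,N)$ which sends $\alpha$ to $P_\alpha$, and a gauge transformation $u$ to left multiplication by $u$, is an equivalence.
\end{lemma}

\begin{proof}
If $\psi\colon P_\alpha\to P_\beta$ is an isomorphism, then $u=\psi(g)g^{-1}$ does not depend on the local section $g$ of $P_\alpha$. Thus $u$ is a global smooth section with $u\ast\alpha=\beta$, and it is the only one inducing $\psi$. An arbitrary torsor $P$ is the sheaf of flat sections of a flat bundle with contractible fibers, and this bundle has a global smooth section $\sigma$. Write the local sections of $P$ as $\sigma g$. Then $\alpha=g\ast0$ does not depend on the local section, and $\sigma g\mapsto g$ is an isomorphism $P\to P_\alpha$.
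\end{proof}

\begin{corollary}\label{cor.kahler}
Let $\fn$ be a semisimple coefficient system on a compact K\"ahler manifold $M$. For $h\in Q(M,\fn)$ put $P(h)=P_{\alpha(h)}$.
\begin{enumerate}
\item Every $N$-torsor on $M$ is isomorphic to some $P(h)$, and $P(0)=N$.
\item Let $u(y)\in N_y$, $y\in M$, be any family of elements. Left multiplication by $u$ on the stalks is an isomorphism of sheaves $P(h)\to P(h')$ if and only if $u\in H^0(M,N)$ and $h'=\Ad(u)h$.
\item For every holomorphic map $\varphi\colon M'\to M$ of compact K\"ahler manifolds we have $\varphi^*P(h)=P(\varphi^*h)$, compatibly with \eqref{equ.stalks}. Likewise, $P(h)$ is compatible with morphisms of semisimple coefficient systems.
\end{enumerate}
\end{corollary}

\begin{proof}
Combine Lemma~\ref{lem.dictionary} with Corollary~\ref{cor.derham}, Proposition~\ref{prop.canonical} and Remark~\ref{rem.natural}.
\end{proof}

When the bracket of $\fn$ is zero, the isomorphism classes of torsors form the group $H^1(M,\fn)$. The class of $P(h)$ is then $h$, up to a universal sign which plays no role below.

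\bigskip
\section{Descent to singular spaces}\label{sec.descent}

We need two elementary facts about locally constant sheaves. By a \emph{set-theoretic section} of a sheaf we mean the choice of an element in each stalk. It is a section in the usual sense if it is continuous as a map into the \'etale space.

\begin{lemma}\label{lem.continuity}
Let $\varphi\colon S'\to S$ be a closed continuous surjection and let $F$ be a sheaf of sets on $S$. A set-theoretic section $s$ of $F$ is continuous if and only if the set-theoretic section $\varphi^*s$ of $\varphi^*F$ is continuous.
\end{lemma}

\begin{proof}
The second condition means that $s\circ\varphi$ is continuous, and $\varphi$ is a quotient map.
\end{proof}

We shall often apply this to the sheaf of isomorphisms between two $N$-torsors. It is locally constant, and its stalks are the sets of isomorphisms between the stalks.

Let $f\colon Y\to X$ be a surjective holomorphic map of compact complex spaces and let $\fn$ be a coefficient system on $X$. A \emph{descent datum} on a torsor $P\in\Tors(Y,N)$ is a family of isomorphisms of $N_{f(y)}$-torsors
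\[ \psi(y,y')\colon P_{y'}\to P_y,\qquad (y,y')\in Y\times_XY, \]
which is continuous on $Y\times_XY$ and satisfies $\psi(y,y')\psi(y',y'')=\psi(y,y'')$.

\begin{lemma}\label{lem.descent}
Pullback is an equivalence from $\Tors(X,N)$ to the groupoid of $N$-torsors on $Y$ equipped with a descent datum.
\end{lemma}

\begin{proof}
Full faithfulness follows from Lemma~\ref{lem.continuity}. Given $(P,\psi)$, let $P'$ be the sheaf on $X$ whose sections over $U$ are the sections $s$ of $P$ over $f^{-1}(U)$ such that
\begin{equation}\label{equ.invariant}
\psi(y,y')s(y')=s(y)\qquad\text{whenever } f(y)=f(y')\in U .
\end{equation}
Fix $x\in X$, $y_0\in f^{-1}(x)$ and $v\in P_{y_0}$. Then $s(y)=\psi(y,y_0)v$ is a continuous section of $P$ over the compact set $f^{-1}(x)$. It extends to a neighborhood of this set, hence to $f^{-1}(U)$ for some neighborhood $U$ of $x$. The pairs $(y,y')$ satisfying \eqref{equ.invariant} form an open subset of $Y\times_XY$ containing the fiber over $x$. Since $Y\times_XY\to X$ is closed, \eqref{equ.invariant} holds after shrinking $U$. Thus $P'$ has local sections.

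Two sections of $P'$ over $U$ differ by a section of $N$ over $f^{-1}(U)$ which is constant on the fibers of $f$. By Lemma~\ref{lem.continuity} it comes from $U$. Hence $P'$ is an $N$-torsor, and its pullback is $(P,\psi)$.
\end{proof}

For the rest of this section $X$ is a connected compact complex space of class $\sC$ and $f\colon Y\to X$ is a K\"ahler resolution. The fiber product $Y\times_XY$ is an analytic subset of the K\"ahler manifold $Y\times Y$. By embedded resolution of its irreducible components, there is a surjective holomorphic map
\[ (p,q)\colon Z\to Y\times_XY \]
with $Z$ a compact K\"ahler manifold. We fix such a map. Since $fp=fq$, a coefficient system on $X$ has a well defined pullback to $Z$.

\begin{definition}\label{def.model}
For a coefficient system $\fn$ on $X$ we set
\begin{align*}
C(\fn)&=\{c\in H^0(Y\times_XY,N)\mid c(y,y')\,c(y',y'')=c(y,y'')\},\\
S(\fn)&=\{(c,h)\in C(\fn)\times H^1(Y,\fn)\mid [h,h]=0,\quad p^*h=\Ad(c)\,q^*h\ \text{ in }H^1(Z,\fn)\}.
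\end{align*}
The group $H^0(Y,N)$ acts on $S(\fn)$ by $u\cdot(c,h)=(u\cdot c,\Ad(u)h)$, where $(u\cdot c)(y,y')=u(y)\,c(y,y')\,u(y')^{-1}$.
\end{definition}

\begin{theorem}\label{thm.general}
Let $\fn$ be a coefficient system on $X$ whose pullback to $Y$ is semisimple. There is an equivalence of groupoids, natural in $\fn$,
\[ S(\fn)\act H^0(Y,N)\xrightarrow{\;\sim\;}\Tors(X,N),\qquad (c,h)\mapsto P(c,h), \]
such that $f^*P(c,h)=P(h)$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem.descent} and Corollary~\ref{cor.kahler}(1), the groupoid $\Tors(X,N)$ is equivalent to the groupoid of pairs $(P(h),\psi)$, with $h\in Q(Y,\fn)$ and $\psi$ a descent datum.

Under the identification \eqref{equ.stalks}, every $\psi(y,y')$ is left multiplication by an element $c(y,y')\in N_{f(y)}$, and the cocycle identity for $\psi$ becomes the one in Definition~\ref{def.model}. By Lemma~\ref{lem.continuity} and Corollary~\ref{cor.kahler}(3), the family $\psi$ is continuous if and only if the pullback of $c$ to $Z$ gives an isomorphism of sheaves
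\[ P(q^*h)\to P(p^*h). \]
By Corollary~\ref{cor.kahler}(2), applied on $Z$, this holds if and only if the pullback of $c$ belongs to $H^0(Z,N)$ and $p^*h=\Ad(c)q^*h$. By Lemma~\ref{lem.continuity} again, the first of these conditions means that $c\in H^0(Y\times_XY,N)$. Thus the pairs $(P(h),\psi)$ correspond to the elements of $S(\fn)$.

Finally, by Corollary~\ref{cor.kahler}(2) applied on $Y$, the isomorphisms $P(h)\to P(h')$ are the elements $u\in H^0(Y,N)$ with $h'=\Ad(u)h$. Such an isomorphism carries the descent datum $c$ to $u\cdot c$.
\end{proof}

The set $C(\fn)$ describes the torsors on $X$ which are trivial on $Y$. We now consider the case in which there are no such torsors except the trivial one.

\begin{definition}
A coefficient system $\fn$ on $X$ is \emph{$f$-pure} if it is semisimple both on $X$ and on $Y$, and $f^*\colon H^1(X,\fn)\to H^1(Y,\fn)$ is injective.
\end{definition}

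This property depends only on the underlying local system, and passes to finite direct sums and to direct summands.

\begin{lemma}\label{lem.unibranch}
If $X$ is unibranch, then every semisimple coefficient system on $X$ is $f$-pure.
\end{lemma}

\begin{proof}
By Zariski's main theorem the fibers of $f$ are connected. Since $f$ is proper, the pullback of a connected covering of $X$ is connected. Hence $Y$ is connected and $\pi_1(Y)\to\pi_1(X)$ is surjective. This implies both the semisimplicity on $Y$ and the injectivity on $H^1$.
\end{proof}

\begin{lemma}\label{lem.transitive}
If $\fn$ is $f$-pure, then $H^0(Y,N)$ acts transitively on $C(\fn)$, and the stabilizer of $1$ is $H^0(X,N)$.
\end{lemma}

\begin{proof}
The stabilizer consists of the sections which are constant on the fibers of $f$, so the second claim follows from Lemma~\ref{lem.continuity}. For the first we use induction on the nilpotency class. Let $\fa$ be the last nonzero term of the lower central series of $\fn$. Then $\fn\cong\fa\oplus\fn/\fa$ as a local system, so $\fa$ and $\fn/\fa$ are $f$-pure and $H^0(Y,\fn)\to H^0(Y,\fn/\fa)$ is surjective. By induction, every orbit contains an element $c\in C(\fa)$. The $\exp(\fa)$-torsor $P(c,0)$ is trivial on $Y$, and hence on $X$, because $f^*$ is injective on $H^1(X,\fa)$. By Theorem~\ref{thm.general} for $\fa$, the element $c$ is in the orbit of $1$.
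\end{proof}

\begin{theorem}\label{thm.pure}
If $\fn$ is $f$-pure, then $h\mapsto P(1,f^*h)$ defines an equivalence of groupoids, natural in $\fn$,
\[ Q(X,\fn)\act H^0(X,N)\xrightarrow{\;\sim\;}\Tors(X,N). \]
Moreover, a class $h\in H^1(X,\fn)$ satisfies $[h,h]=0$ as soon as $f^*[h,h]=0$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm.general} and Lemma~\ref{lem.transitive}, the groupoid $\Tors(X,N)$ is equivalent to $S_1(\fn)\act H^0(X,N)$, where
\[ S_1(\fn)=\{k\in H^1(Y,\fn)\mid [k,k]=0,\ p^*k=q^*k\}. \]
Clearly $f^*$ embeds $Q(X,\fn)$ into $S_1(\fn)$. We have to show that it is onto.

First replace the bracket of $\fn$ by zero. If $p^*k=q^*k$, then $P(k)$ is the pullback of $P(1,k)$, and therefore $k=f^*h$ for a unique $h\in H^1(X,\fn)$.

Now return to the given bracket and assume that $f^*[h,h]=0$. The coefficient system $\fn'=\fn\otimes t\,\C[t]/(t^3)$ is $f$-pure and $(f^*h)t\in S_1(\fn')$, so we have an $\exp(\fn')$-torsor $P(1,(f^*h)t)$ on $X$. By naturality and by the injectivity of $f^*$, its reduction modulo $t^2$ has class $\pm ht$. Lemma~\ref{lem.secondorder} gives $[h,h]=0$.
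\end{proof}

\bigskip
\section{Quadratic groups}

It is convenient to isolate the property of the fundamental group expressed by Theorem~\ref{thm.pure}.

\begin{definition}\label{def.quadratic}
A finitely generated group $\Gamma$ is \emph{quadratic} if, for every nilpotent $\Gamma$-Lie algebra $\fn$ which is semisimple as a $\Gamma$-module, there is an $N^\Gamma$-equivariant map
\[ s\colon Q(\Gamma,\fn)\to Z^1(\Gamma,N), \]
natural in $\fn$, such that
\begin{equation}\label{equ.quadratic}
\frac{N\times Q(\Gamma,\fn)}{N^\Gamma}\longrightarrow Z^1(\Gamma,N),\qquad (n,h)\mapsto n\cdot s(h),
\end{equation}
is bijective. Here $u\in N^\Gamma$ acts by $(n,h)\mapsto(nu^{-1},\Ad(u)h)$.
\end{definition}

\begin{proposition}\label{prop.unibranch}
The fundamental group of a connected unibranch compact complex space $X$ of class $\sC$ is quadratic.
\end{proposition}

\begin{proof}
The group is finitely generated since $X$ is a finite polyhedron. Choose $y\in Y$ and take $x=f(y)$ as base point. By Lemma~\ref{lem.unibranch} we may apply Theorem~\ref{thm.pure}. The stalk of $P(1,f^*h)$ at $x$ is $P(f^*h)_y=N$. Let $s(h)$ be the cocycle defined by the point $1$ of this stalk; then $n\cdot s(h)$ is the cocycle defined by the point $n^{-1}$.

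By Theorem~\ref{thm.pure}, every pointed torsor is isomorphic to one of the form $(P(1,f^*h),n^{-1})$. The pointed torsors given by $(n,h)$ and $(n',h')$ are isomorphic if and only if $h'=\Ad(u)h$ and $n'^{-1}=un^{-1}$ for some $u\in N^\Gamma$. This proves both the equivariance of $s$ and the bijectivity of \eqref{equ.quadratic}.
\end{proof}

The fibers of a resolution may be replaced by arbitrary subvarieties.

\begin{proposition}\label{prop.quotients}
Let $Y$ be a connected compact K\"ahler manifold and let $T_i\to Y$ be any family of holomorphic maps from connected compact complex spaces of class $\sC$. The quotient $\Gamma$ of $\pi_1(Y)$ by the normal subgroup generated by the images of the groups $\pi_1(T_i)$ is quadratic.
\end{proposition}

\begin{proof}
Regard a semisimple nilpotent $\Gamma$-Lie algebra $\fn$ as a coefficient system on $Y$. It is constant on every $T_i$, and so a cocycle of $\pi_1(Y)$ factors through $\Gamma$ if and only if the corresponding torsor is trivial on every $T_i$.

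Let $T_i'\to T_i$ be a K\"ahler resolution. We claim that $P(h)$ is trivial on $T_i$ if and only if the pullback $h_i$ of $h$ to $T_i'$ is zero. If $P(h)$ is trivial on $T_i$, then $P(h_i)\cong P(0)$, and $h_i=0$ by Corollary~\ref{cor.kahler}(2). Conversely, if $h_i=0$, then the set-theoretic section $1$ of $P(h)$ becomes continuous on $T_i'$ by Corollary~\ref{cor.kahler}(3), and hence on $T_i$ by Lemma~\ref{lem.continuity}.

For the zero bracket, the claim identifies $H^1(\Gamma,\fn)$ with the subspace of $H^1(Y,\fn)$ where all the $h_i$ vanish. Let $h$ belong to this subspace, with $[h,h]=0$ in $H^2(Y,\fn)$. The claim for the class $ht$, together with Lemma~\ref{lem.secondorder}, shows that $[h,h]=0$ in $H^2(\Gamma,\fn)$. Thus $P(h)$ comes from $\Gamma$ precisely when $h\in Q(\Gamma,\fn)$. We conclude as in Proposition~\ref{prop.unibranch}, using Corollary~\ref{cor.kahler} in place of Theorem~\ref{thm.pure}.
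\end{proof}

\bigskip
\section{Representation schemes and relative completions}

Let $\Gamma$ be a finitely generated group, $G$ a linear algebraic group and $\rho\colon\Gamma\to G$ a representation. The group $\Gamma$ acts on the Lie algebra $\fg$ of $G$ by $\Ad\circ\rho$. The formal neighborhood of $\rho$ in $\Hom(\Gamma,G)$ is the functor $R_\rho$ which associates to $A\in\Art$ the set of liftings $\Gamma\to G(A)$ of $\rho$. Since the kernel of $G(A)\to G$ is $\exp(\fg\otimes\fm_A)$, writing a lifting as $\gamma\mapsto z(\gamma)\rho(\gamma)$ gives
\[ R_\rho(A)=Z^1(\Gamma,\exp(\fg\otimes\fm_A)). \]
We shall use the following fact, which is immediate by induction on the length of $A$. If $\fg=\fg_0\oplus\fp$ as a vector space, with $\fg_0$ a subalgebra, then $\exp(\fp\otimes\fm_A)$ is a system of representatives for the left cosets, and also for the right cosets, of $\exp(\fg_0\otimes\fm_A)$ in $\exp(\fg\otimes\fm_A)$.

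\begin{theorem}\label{thm.gm}
Let $\Gamma$ be a quadratic group and assume that $\fg$ is a semisimple $\Gamma$-module, as is the case when $\rho$ is reductive. Then the germ of $\Hom(\Gamma,G)$ at $\rho$ is analytically isomorphic to the germ at $0$ of the cone \eqref{equ.cone}.
\end{theorem}

\begin{proof}
Let $\fp$ be a complement of $\fg^\Gamma$ in $\fg$. Applying Definition~\ref{def.quadratic} to $\fn=\fg\otimes\fm_A$, we get a bijection
\[ (\fp\otimes\fm_A)\times Q(\Gamma,\fg\otimes\fm_A)\to R_\rho(A),\qquad (a,h)\mapsto e^a\cdot s(h), \]
which is natural in $A$. The coboundary map identifies $\fp$ with $B^1(\Gamma,\fg)$, so that $Z^1(\Gamma,\fg)\cong\fp\oplus H^1(\Gamma,\fg)$. Hence the left hand side is the formal neighborhood of $0$ in the cone \eqref{equ.cone}. The two completed local rings are therefore isomorphic, and formally isomorphic analytic germs are isomorphic by Artin's theorem \cite{Art68}.
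\end{proof}

\begin{remark}
The proof uses only the coefficient systems $\fg\otimes\fm_A$. Hence, by Theorem~\ref{thm.pure}, the conclusion holds on every connected $X$ of class $\sC$, unibranch or not, provided that $\fg$ is semisimple on $X$ and on $Y$ and that $H^1(X,\fg)\to H^1(Y,\fg)$ is injective. In this situation, a first order deformation $u$ of $\rho$ is tangent to an analytic arc of representations if and only if $[u,u]$ vanishes in $H^2(Y,\fg)$.
\end{remark}

Without the injectivity assumption we obtain the following description.

\begin{corollary}\label{cor.arbitrary}
Let $X$ be an irreducible compact complex space of class $\sC$, with K\"ahler resolution $Y$, and let $\rho\colon\pi_1(X)\to G$ be a representation such that $\fg$ is a semisimple $\pi_1(Y)$-module. Let $R^0_\rho\subseteq R_\rho$ be the subfunctor of the deformations whose pullback to $Y$ is trivial up to conjugation. Then $R^0_\rho$ is a formal scheme, and $R_\rho$ is isomorphic to the closed formal subscheme of $R_\rho^0\times H^1(Y,\fg)^{\wedge}$ defined by
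\[ [h,h]=0,\qquad \Lambda h=0, \]
where $\Lambda$ is a matrix of formal functions on $R^0_\rho$. In particular $R_\rho^0$ is a retract of $R_\rho$.
\end{corollary}

\begin{proof}
Since $Y$ is connected, $\fg_0=H^0(Y,\fg)$ is a subalgebra of $\fg$. Let $\fp$ be a complement of $\fg_0$, and put $\fn=\fg\otimes\fm_A$. By Theorem~\ref{thm.general}, the isomorphism classes of pointed torsors are the orbits of $\exp(\fg_0\otimes\fm_A)$ on $S(\fn)\times N$, where the action on $N$ is by left multiplication. Hence
\[ R_\rho(A)\cong S(\fn)\times(\fp\otimes\fm_A). \]
By Corollary~\ref{cor.kahler}(2), the subfunctor $R^0_\rho$ is given by $h=0$, so that $R_\rho^0(A)\cong C(\fn)\times(\fp\otimes\fm_A)$. Via the logarithm, $A\mapsto C(\fg\otimes\fm_A)$ is a closed formal subscheme of the finite dimensional vector space $H^0(Y\times_XY,\fg)$. The equations in the statement are those of Definition~\ref{def.model}, with $\Lambda=p^*-\Ad(c)q^*$.
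\end{proof}

We now turn to relative completions. Let $\rho\colon\Gamma\to G$ be a Zariski dense representation into a reductive group. The \emph{completion of $\Gamma$ relative to $\rho$} is an extension $\widehat G$ of $G$ by a prounipotent group, together with a lifting $\sigma\colon\Gamma\to\widehat G$ of $\rho$, with the following universal property \cite{Hai98}. For every extension $G'$ of $G$ by a unipotent group, composition with $\sigma$ is a bijection from the morphisms $\widehat G\to G'$ over $G$ to the liftings $\Gamma\to G'$ of $\rho$.

Consider the pro-finite dimensional $G$-modules
\[ E_i=\prod_{V}H^i(\Gamma,V)^*\otimes V,\qquad i=1,2, \]
where $V$ runs over the isomorphism classes of irreducible $G$-modules. By Schur's lemma, for every finite dimensional $G$-module $W$ the space of continuous $G$-linear maps $E_i\to W$ is $H^i(\Gamma,W)$. Therefore the natural maps $H^1(\Gamma,W)\to H^2(\Gamma,\bigwedge^2W)$, $h\mapsto h\wedge h$, are induced by a morphism from $E_2$ to the completed exterior square of $E_1$. We regard the latter as the degree $2$ part of the free pronilpotent Lie algebra $\widehat{\mathbb{L}}(E_1)$, and we denote by
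\[ \fq=\widehat{\mathbb{L}}(E_1)/(E_2) \]
the quotient by the closed ideal generated by the image of $E_2$. By construction, for every finite dimensional nilpotent Lie algebra $\fn$ with an algebraic action of $G$, the set of continuous $G$-equivariant Lie morphisms $\fq\to\fn$ is $Q(\Gamma,\fn)$.

\begin{theorem}\label{thm.completion}
If $\Gamma$ is quadratic, then its completion relative to $\rho$ is isomorphic to $\exp(\fq)\rtimes G$.
\end{theorem}

\begin{proof}
By Zariski density, every $G$-module is a semisimple $\Gamma$-module with the same invariants. The projections of $\fq$ onto its finite dimensional $G$-quotients $\fn$ form a compatible family of elements of the sets $Q(\Gamma,\fn)$. Since $s$ is natural, they give a cocycle $\Gamma\to\exp(\fq)$, i.e., a lifting $\sigma\colon\Gamma\to\exp(\fq)\rtimes G$ of $\rho$. Again by naturality, the image of this cocycle under any $h\colon\fq\to\fn$ is $s(h)$.

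By Mostow's theorem \cite{Mos56}, an extension of $G$ by a unipotent group $N=\exp(\fn)$ is a semidirect product $N\rtimes G$, and all its algebraic splittings are conjugate under $N$. Hence every morphism $\exp(\fq)\rtimes G\to N\rtimes G$ over $G$ is the composite of $\exp(h)\rtimes\mathrm{id}_G$, for some $h\in Q(\Gamma,\fn)$, with conjugation by some $n\in N$. The pair $(n,h)$ is unique up to the action of $N^G=N^\Gamma$. The composite of this morphism with $\sigma$ is the lifting of $\rho$ given by the cocycle $n\cdot s(h)$. Thus the universal property is exactly the bijectivity of \eqref{equ.quadratic}.
\end{proof}

The theorem stated in the introduction follows from Proposition~\ref{prop.unibranch} and Theorems~\ref{thm.gm} and~\ref{thm.completion}. When $G$ is trivial, its second part reduces to the $1$-formality theorem of \cite{ADH16}. We end with groups for which the $1$-formality of finite index subgroups gives no obstruction.

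\begin{example}\label{ex.symplectic}
Let $B=\Z[t_1,t_2]/(t_1,t_2)^3$, let $J\subset B$ be the ideal $(t_1,t_2)$, and let $g\ge2$. Then
\[ \Gamma=\mathrm{Sp}_{2g}(B)=U\rtimes\mathrm{Sp}_{2g}(\Z), \]
where $U$ is a finitely generated torsion free nilpotent group. Its complex Malcev Lie algebra is $\fg\otimes_\Z J$, with $\fg=\mathfrak{sp}_{2g}(\C)$. In particular $\Gamma$ is finitely presented. Recall that every finite index subgroup $\Delta$ of $\mathrm{Sp}_{2g}(\Z)$ is Zariski dense in $G=\mathrm{Sp}_{2g}(\C)$ and satisfies $H^1(\Delta,\C)=H^1(\Delta,\fg)=0$, see \cite[Ch.~IX]{Mar91}. Since $\fg\otimes J/J^2$ has no trivial quotient, every finite index subgroup of $\Gamma$ has vanishing first Betti number, and is therefore $1$-formal.

Let $\rho\colon\Gamma\to G$ be the reduction modulo $J$. Since $H^0$ and $H^1$ of $\mathrm{Sp}_{2g}(\Z)$ with coefficients in $\fg$ vanish, every element of $R_\rho(A)$ is conjugate, by a unique element of $\exp(\fg\otimes\fm_A)$, to a lifting which agrees with $\rho$ on $\mathrm{Sp}_{2g}(\Z)$. Such liftings are the equivariant homomorphisms $U\to\exp(\fg\otimes\fm_A)$, i.e., the $G$-equivariant Lie morphisms $\fg\otimes J\to\fg\otimes\fm_A$. By Schur's lemma these are the maps $\mathrm{id}_\fg\otimes\psi$, with $\psi\colon J\otimes\C\to\fm_A$ linear and multiplicative. Hence the completed local ring of $\Hom(\Gamma,G)$ at $\rho$ is a power series ring over $\C[t_1,t_2]/(t_1,t_2)^3$.

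This ring is singular and its minimal presentation has no equation of order $2$, so the germ is not a quadratic cone. Therefore $\Gamma$ is not the fundamental group of a normal complex projective variety.
\end{example}

\end{document}
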